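# Sharp uniform-in-time propagation of chaos for vortex and Coulomb systems at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $k$ out of $N$ interacting Brownian particles are within relative entropy $Ck^2/N^2$ of the mean-field product law, uniformly in time, for two singular models. The first is the viscous vortex model at any viscosity, on the plane or the torus. The second is the repulsive Coulomb gas at any temperature, on $\mathbb T^2$ or $\mathbb T^3$. For the Coulomb gas we also show that this rate is optimal, and that it fails in dimension $d\ge5$. The main tool is a new inequality for exchangeable laws, which turns a bound on the Rényi divergence of the whole system into sharp bounds on its marginals.

## 1. Introduction

Consider the particle system and its mean-field limit
$$dX^i_t=-\kappa X^i_t\,dt+\frac1{N-1}\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sqrt2\,dW^i_t,\qquad 1\le i\le N,$$
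$$\partial_t\mu_t=\Delta\mu_t-\operatorname{div}\big(\mu_t(K*\mu_t-\kappa x)\big).$$
The space is $\mathbb R^d$, or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ with $\kappa=0$. The initial positions are i.i.d. with law $\mu_0$. Let $P_t$ be the law of the system and $P_t^k$ its $k$-particle marginal. We identify measures with their densities. *Sharp uniform-in-time propagation of chaos* is the relative entropy estimate
$$\sup_{t\ge0}H(P^k_t\,|\,\mu_t^{\otimes k})\le C\,\frac{k^2}{N^2}\qquad\text{for all }N\ge2,\ 1\le k\le N.\tag{$\star$}$$
It implies the rate $k/N$ in total variation. After a change of time, low temperature or low viscosity means large $K$.

### Previous results

*Regular forces.* Lacker [12] discovered the rate $k^2/N^2$ and showed that it is optimal for Gaussian models. Lacker and Le Flem [13] made it uniform in time at high temperature. Monmarché, Ren and Wang [14] extended this to non-convex potentials.

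*Singular forces, non-sharp rates.* The relative entropy and modulated free energy methods [11, 3] estimate the full $N$-particle law. They are uniform in time in [10, 4, 14], and the relevant partition functions were recently bounded uniformly in $N$ [18, 19]. Passing to marginals by superadditivity gives at best $k/N$ in entropy. In particular, [14] notes that its vortex result, Theorem 4.12, does not give the sharp rate.

*Singular forces, sharp rates.* S. Wang [17] proved $(\star)$ for the vortex model on $\mathbb T^2$ at high viscosity. At arbitrary viscosity he obtained $e^{Ck}/N^2$ for short times, and left open whether the restriction can be lifted. Feng and Z. Wang [7] treated the plane, again at high viscosity. Duerinckx and Jabin [6] obtained the sharp order in $N$ for $K\in L^2$ and short times.

The Coulomb force is covered by none of these sharp results. To our knowledge, no sharp marginal rate was known for the Coulomb dynamics at any temperature.

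### Results

The first theorem involves no dynamics.

**Theorem A.** *Let $(\mathbb X,\mu)$ be a standard probability space and $p\in(1,2]$. Let $P$ be an exchangeable law on $\mathbb X^N$ with $\|dP/d\mu^{\otimes N}\|_{L^p(\mu^{\otimes N})}\le A$. Then, for $1\le k\le N$,*
$$H(P^k|\mu^{\otimes k})-kH(P^1|\mu)=H\big(P^k|(P^1)^{\otimes k}\big)\le C(p,A)\frac{k^2}{N^2}.$$

Bounded entropy would not suffice. Take $\mu$ uniform on $\{0,1\}$ and $P=(1-\frac1N)\mu^{\otimes N}+\frac1{2N}(\delta_{0\cdots0}+\delta_{1\cdots1})$. Then $P^1=\mu$ and $H(P|\mu^{\otimes N})\le\log2$. But $H(P^k|\mu^{\otimes k})\ge c/N$ for $k=\lceil2\log_2N\rceil$, as one sees from the event that all $k$ coordinates agree.

**Theorem B (whole space).** *Let $d\ge2$ and $K(x)=Jx/|x|^2$, where $J$ is any antisymmetric matrix. Suppose that $\log\mu_0+\kappa_0|x|^2/2$ is Lipschitz for some $\kappa_0>0$. Then $(\star)$ holds for $\kappa=\kappa_0$ and for $\kappa=0$.*

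The case $\kappa=\kappa_0$ is the model of [14, Theorem 4.12]. The case $d=2$, $\kappa=0$ is the vortex approximation of the Navier–Stokes equation in the plane.

On $\mathbb T^d$, let $\gamma_\tau$ be the kernel of $e^{\tau\Delta}$ and set
$$g=\int_0^\infty(\gamma_\tau-1)\,\tau^{\alpha-1}d\tau,\qquad \alpha=\frac{d-s}2.$$
This is the periodic Riesz potential. Its singularity is a multiple of $|x|^{-s}$, or of $-\log|x|$ if $s=0$. The Coulomb case is $s=d-2$.

**Theorem C (torus).** *Let $d\ge2$ and $0\le s\le\min(1,d-2)$. Let $K=(J-\beta I)\nabla g$ with $J$ antisymmetric, where either $\beta>0$, or $\beta=0=s$. If $\mu_0$ is smooth and positive, then $(\star)$ holds.*

This includes the periodic vortex model and the Coulomb gas for $d=2,3$, with no smallness condition.

**Proposition D (optimality).** *Let $K$ and $\mu_0$ be of the form in Theorem C, with $\beta>0$, and let $N$ be large.*

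1. *If $0\le s\le\min(1,d-2)$, then $\sup_tH(P_t^k|\mu_t^{\otimes k})\ge ck^2/N^2$ for $2\le k\le N$.*
2. *If $d/2<s\le d-2$, then $\sup_tH(P^2_t|\mu_t^{\otimes2})\ge cN^{-d/s}$. Thus $(\star)$ fails for the Coulomb gas when $d\ge5$.*

We do not treat the borderline Coulomb case $d=4$, or attractive forces.

### Method

The restrictions in earlier work arise when closing a hierarchy of entropy inequalities. We instead propagate an $L^p$ bound on the full relative density, letting $p$ decrease in time. A strong interaction only pushes $p$ closer to $1$, which Theorem A allows. It then remains to estimate the one-particle marginal.

### Notation and tools

Constants $c,C>0$ never depend on $N$, $k$, time, or a regularization parameter. Put $\Phi(r)=r\log r-r+1$. For symmetric $W$ on $\mathbb X^2$, set
$$\widetilde W(x,y)=\int W\,d(\delta_x-\mu)\otimes(\delta_y-\mu),\qquad U_\mu(W)=\frac1{N-1}\sum_{i<j}\widetilde W(x_i,x_j).$$
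An even function $g$ is identified with the kernel $g(x-y)$.

We use two inequalities of Giné, Latała and Zinn [8], combined with decoupling [5]. The first is Rosenthal's inequality for $U$-statistics: for $m\ge2$, with norms taken under powers of $\mu$,
$$\Big\|\sum_{i\ne j}\widetilde W(x_i,x_j)\Big\|_m^m\le C_m\Big[\big(N^2\|W\|_2^2\big)^{m/2}+N\!\int\!\big(N\|W(x,\cdot)\|_2^2\big)^{m/2}\mu(dx)+N^2\|W\|_m^m\Big].\tag{U1}$$

For the second, suppose $|W|\le R$ and $\sup_x\|W(x,\cdot)\|_2\le\varepsilon$. By [8, Theorem 3.3], the tail of $|U_\mu(W)|$ at $t$ is exponentially small in $\min\{t^2/\varepsilon^2,\,t/\varepsilon,\,(Nt^2/\varepsilon^2)^{1/3},\,(Nt/R)^{1/2}\}$. Hence, for a universal $L_0$,
$$\mu^{\otimes N}(|U_\mu(W)|>t)\le L_0e^{-t/(L_0\varepsilon)}\qquad\text{for }0\le t\le N\min(\varepsilon,\varepsilon^2/R).\tag{U2}$$

## 2. Proof of Theorem A

We first prove the case $k=2$, with a constant independent of $\mathbb X$. Applying it to blocks of particles will give the general case.

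Write $h=dP/d\mu^{\otimes N}$, $\nu=P^1=h_1\mu$ and $p'=p/(p-1)$. Let $\mathbb E$ denote expectation under $P$. Hölder's inequality gives
$$\mathbb E|F|\le A\|F\|_{L^{p'}(\mu^{\otimes N})}.\tag{2.1}$$
By Jensen's inequality $H(P|\mu^{\otimes N})\le p'\log A$, so $H(\nu|\mu)\le C/N$ by superadditivity. With $B_0=\{h_1\notin[\frac12,2]\}$, it follows that
$$(\mu+\nu)(B_0)+\int_{B_0^c}(h_1-1)^2d\mu\le C/N.\tag{2.2}$$
Set $r=dP^2/d\nu^{\otimes2}$ and $I=\int\Phi(r)\,d\nu^{\otimes2}$, which is finite. We claim that $I\le C/N^2$.

**Step 1: rare sets.** We show that if $B\supset B_0$ and $(\mu+\nu)(B)\le C/N$, then
$$\int_{B\times\mathbb X}\Phi(r)\,d\nu^{\otimes2}\le C/N^2.\tag{2.3}$$
Let $n_B=\sum_i1_B(X_i)$. By (2.1), every moment of $n_B$ under $P$ is bounded. Let $P_x$ be the law of $(X_2,\dots,X_N)$ given $X_1=x$. The left side of (2.3) equals
$$\int_BH(P_x^1|\mu)\,\nu(dx)-\mathbb E\big[1_B(X_1)\log h_1(X_2)\big].$$

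By superadditivity, $N-1$ times the first term is at most
$$\int_BH(P_x|\mu^{\otimes(N-1)})\,\nu(dx)=\mathbb E[1_B(X_1)\log h]-\int_Bh_1\log h_1\,d\mu\le\frac{\mathbb E[n_B\log_+h]}N+\mu(B).$$
This is at most $C/N$, because $\mathbb E\log_+^2h\le C\|h\|_p^p$.

For the second term, use $-\log h_1\le\ell_1+\ell_2$, where $\ell_1=-1_{B_0^c}\log h_1$ and $\ell_2=1_{B_0}\log_+(1/h_1)$. By (2.2) and $\int(h_1-1)d\mu=0$,
$$|\ell_1|\le1,\qquad \int\ell_1^2d\mu+\Big|\int\ell_1d\mu\Big|\le C/N.$$
The classical Rosenthal inequality and (2.1) then bound all moments of $\sum_j\ell_1(X_j)$. Therefore
$$N(N-1)\,\mathbb E[1_B(X_1)\ell_1(X_2)]\le\mathbb E\Big[n_B\Big(1+\Big|\sum_j\ell_1(X_j)\Big|\Big)\Big]\le C.$$
Finally, $\ell_2$ is supported in $B$ and $\int\ell_2^2d\nu\le\mu(B_0)$. So
$$(N-1)\,\mathbb E[1_B(X_1)\ell_2(X_2)]\le\mathbb E[n_B1_B(X_2)\ell_2(X_2)]\le\Big(\frac{\mathbb En_B^3}N\Big)^{1/2}\mu(B_0)^{1/2}\le\frac CN.$$
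This proves (2.3).

**Step 2: the bulk.** Put $Z=N^2I$ and assume $Z\ge1$. The function $f_0=\log\frac{1+r}2$ satisfies
$$f_0^2+|f_0|^{p'}\le C\Phi(r),\qquad\Phi(r)\le C(r-1)f_0.$$
For $x\notin B_0$, let $a(x)=\int_{B_0^c}f_0(x,y)^2\mu(dy)$. Since $\mu$ and $\nu$ are comparable on $B_0^c$, we have $\int_{B_0^c}a\,d\mu\le CZ/N^2$. By Markov's inequality, Step 1 applies to
$$B=B_0\cup\{x\notin B_0:a(x)>Z/N\}.$$
The symmetric function $f=f_01_{B^c\times B^c}$ satisfies
$$\|f\|_2^2+\|f\|_{p'}^{p'}\le CZ/N^2,\qquad\sup_x\|f(x,\cdot)\|_2^2\le Z/N.$$
Each term of (U1), with $m=p'$, is thus at most $CZ^{p'/2}$. By (2.1), $|\int\tilde f\,dP^2|\le C\sqrt Z/N^2$.

The difference $f-\tilde f$ is a sum of functions of one variable, so
$$\int f\,d(P^2-\nu^{\otimes2})=\int\tilde f\,dP^2-\int f\,d(\nu-\mu)^{\otimes2}.$$
By (2.2), the last integral is bounded by $C\|f\|_2/N\le C\sqrt Z/N^2$. Together with (2.3),
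$$I\le\frac C{N^2}+C\int f\,d(P^2-\nu^{\otimes2})\le\frac{C(1+\sqrt Z)}{N^2}.$$
Hence $Z\le C$, which proves the claim.

**Step 3: blocks.** Let $T_k=H(P^k|\nu^{\otimes k})$. If $2k\le N$, form $\lfloor N/k\rfloor$ disjoint blocks of $k$ particles. Their joint law is exchangeable and satisfies the hypothesis over $(\mathbb X^k,\mu^{\otimes k})$ with the same $p$ and $A$. The claim gives
$$T_{2k}-2T_k=H(P^{2k}|P^k\otimes P^k)\le Ck^2/N^2.$$
Divide by $2k$ and sum over powers of two, starting from $T_1=0$. This gives $T_k\le Ck^2/N^2$ for every power of two $k\le N$. Since $T_k$ increases with $k$, the bound extends to all $k\le N/2$. For $k>N/2$, use $T_k\le H(P|\mu^{\otimes N})\le C$. ∎

## 3. Propagation of Rényi bounds

The first lemma is a variant of estimates in [11, 18, 19]. We prove it by a truncation in the manner of Nelson.

**Lemma 3.1.** *There are universal $\varepsilon_0,C_0$ with the following property. If $W\ge-\varepsilon_0$ and $\sup_x\|W(x,\cdot)\|_{L^2(\mu)}\le\varepsilon_0$, then $\int e^{-U_\mu(W)}d\mu^{\otimes N}\le C_0$.*

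*Proof.* Adding a constant, we may assume $W\ge0$, with $\varepsilon=2\varepsilon_0$ in place of $\varepsilon_0$. Any kernel $W'\ge0$ satisfies $U_\mu(W')\ge-N\sup_x\int W'(x,\cdot)d\mu$. In particular $U_\mu(W)\ge-N\varepsilon$.

For $0<t\le N\varepsilon$, put $R=N\varepsilon^2/t$. Since $(W-R)_+\le W^2/R$, we get $U_\mu((W-R)_+)\ge-t$. Applying (U2) to $W\wedge R$ gives
$$\mu^{\otimes N}(U_\mu(W)<-2t)\le L_0e^{-t/(L_0\varepsilon)}.$$
Take $\varepsilon=1/(4L_0)$. ∎

Let $L=\Delta+b\cdot\nabla$ be the generator of a regularized particle system. The next lemma uses Gross's device of a varying exponent [9], here with a decreasing exponent.

**Lemma 3.2.** *Let $Q_t>0$ solve $\partial_tQ=L^*Q-\Gamma Q$. Suppose that $\int e^{\Gamma_t/\omega(t)}Q_t\le C$, where $\omega>0$ is integrable on $(0,\infty)$. Let $\rho>0$ solve $\partial_t\rho=L^*\rho$ for $t>t_0$, and put $f=\rho/Q$. Given $p_0\in(1,2]$, define $p=p(t)$ by*
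$$1-\frac1{p(t)}=\Big(1-\frac1{p_0}\Big)\exp\Big(-\int_{t_0}^t\omega\Big).$$
*Then $p(t)$ is bounded away from $1$, and*
$$\frac d{dt}\log\|f\|_{L^p(Q)}\le C\omega-(p-1)\frac{\int f^{p-2}|\nabla f|^2Q}{\int f^pQ}.$$

*Proof.* For fixed $p$, integration by parts gives
$$\frac d{dt}\int f^pQ=-p(p-1)\int f^{p-2}|\nabla f|^2Q+(p-1)\int\Gamma f^pQ.\tag{3.1}$$
Let $R=f^pQ/\int f^pQ$ and $\mathrm{Ent}=\int R\log(R/Q)$. Apart from the gradient term, the derivative of $\log\|f\|_{L^{p(t)}(Q)}$ is
$$\frac{\dot p}{p^2}\,\mathrm{Ent}+\Big(1-\frac1p\Big)\int\Gamma R.$$
The entropy inequality gives $\int\Gamma R\le\omega\,(\mathrm{Ent}+C)$. Since $\dot p/p^2=-(1-1/p)\omega$, the entropy terms cancel. ∎

## 4. Proof of Theorem B

The force $K$ is homogeneous of degree $-1$. So if $X$ solves the system with $\kappa=0$, then $e^{-\kappa_0t}X_{(e^{2\kappa_0t}-1)/(2\kappa_0)}$ solves it with $\kappa=\kappa_0$ (see also [16]). The same transformation applies to the limit, and it preserves relative entropy. We may therefore assume $\kappa=\kappa_0$.

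### 4.1 Known estimates

Regularize $K$ and $\log\mu_0$ with a radial mollifier, as in [14, §4.5]. The regularized laws converge weakly by [14, Propositions 4.3 and 4.4]. By lower semicontinuity of entropy, it suffices to prove $(\star)$ uniformly in the regularization. The growth bounds of [14, §4.5.2] justify the calculus below.

Put $u_t=\log\mu_t+\kappa|x|^2/2$. Theorems 4.6 and 4.11 of [14] are proved there uniformly in the regularization. They give a time-uniform log-Sobolev inequality for $\mu_t$, and
$$\|\nabla u_t\|_\infty\le C,\qquad\|\nabla^2u_t\|_\infty\le Ce^{-ct}/\sqrt{t\wedge1}.\tag{4.1}$$

The regularized $K$ is odd and divergence-free, with $K(z)\cdot z=0$ and $|K(z)|\le C/|z|$. Also $K=\operatorname{div}\Xi$ for a uniformly bounded matrix field $\Xi$, because $\operatorname{div}(x\otimes x/|x|^2)=(d-1)x/|x|^2$.

We will use the weighted Pinsker inequality [1]: if $\int e^{c|x|^2}d\sigma\le C$, then
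$$\int(1+|x|)\,|\sigma'-\sigma|\le C\sqrt{H(\sigma'|\sigma)}.\tag{4.2}$$

### 4.2 The Rényi bound

Take $Q=\mu_t^{\otimes N}$. Since $\operatorname{div}K=0$, symmetrization gives $\Gamma=U_{\mu_t}(\psi)$, where
$$\psi(x,y)=-K(x-y)\cdot\big(\nabla\log\mu_t(x)-\nabla\log\mu_t(y)\big).$$
Because $K(z)\cdot z=0$, we have $|\psi|\le C\|\nabla^2u_t\|_\infty$. Lemmas 3.1 and 3.2 therefore apply with $\omega=Ce^{-ct}/\sqrt{t\wedge1}$ and $p_0=2$.

Let $h=P_t/\mu_t^{\otimes N}$. It equals $1$ at time zero, and $\|h\|_p\ge1$ always. So $p(t)\ge p_*>1$ and
$$\|h\|_{L^{p(t)}(\mu_t^{\otimes N})}\le C,\qquad\int_0^\infty D\,dt\le C,\quad\text{where }D=\int h^{p(t)-2}|\nabla h|^2d\mu_t^{\otimes N}.\tag{4.3}$$
By Theorem A, it remains to show $H(P^1_t|\mu_t)\le C/N^2$ for large $N$.

### 4.3 The one-particle marginal

Drop $t$ from the notation and set
$$\nu=P^1,\qquad\zeta=\nu-\mu,\qquad\bar\nu=\frac{\nu+\mu}2,\qquad a=\nabla\log\frac{\bar\nu}\mu,$$
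$$E=H(\bar\nu|\mu),\qquad I=\int|a|^2d\bar\nu.$$
Then $E\le H(\nu|\mu)\le CE$. We have $E\le C/N$ by (4.3), and $E\le CI$ by the log-Sobolev inequality.

By (4.1) and (4.3), inequality (4.2) applies to both $\sigma=\mu$ and $\sigma=\nu$. Using also $\int\zeta^2/\bar\nu\le CE$, we get
$$\int(1+|x|)|\zeta|\le C\sqrt E,\qquad\int|a||\zeta|\le C\sqrt{IE}.\tag{4.4}$$

Let $\chi=P^2-\nu\otimes\mu-\mu\otimes\nu+\mu\otimes\mu$, so that $P^2-\nu\otimes\mu=\bar\nu\otimes\zeta-\frac12\zeta\otimes\zeta+\chi$. The equation for $\nu$ then yields
$$\dot E=-I+\tfrac12(T_1+T_2+T_3),$$
$$T_1=\int a\cdot(K*\zeta)\,\bar\nu,\qquad T_2=-\frac12\int a\cdot(K*\zeta)\,\zeta,\qquad T_3=\iint a(x)\cdot K(x-y)\,\chi(x,y).$$

*The term $T_1$.* Integration by parts and symmetrization give $T_1=\frac14\int\psi\,d\zeta^{\otimes2}\le C\omega E$.

*The term $T_2$.* Since $\nabla\zeta=2a\bar\nu+\zeta\nabla\log\mu$, we have $\|K*\zeta\|_\infty\le C\|\nabla\zeta\|_1\le C\sqrt I$. By (4.4), $|T_2|\le CI/\sqrt N$.

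*The term $T_3$.* Put $f(x,y)=\Xi(x-y)^{\mathsf T}a(x)$, so that $|f|\le C|a(x)|$. Integrating by parts in $y$,
$$T_3=\iint f\cdot\nabla\log\mu(y)\,\chi+\iint f\cdot\nabla_y\Big(\frac{\chi}{\mu^{\otimes2}}\Big)\,d\mu^{\otimes2}=:T_3'+T_3''.$$
Write $\chi=(P^2-\nu^{\otimes2})+\zeta^{\otimes2}$, and apply (4.2) to the law of $X_2$ given $X_1$. With Theorem A and (4.4), this gives
$$|T_3'|\le C\sqrt I\,\Big(\sqrt{H(P^2|\nu^{\otimes2})}+E\Big)\le C\sqrt I/N.$$

For $T_3''$, let
$$S=\sum_{i<N}\Big(f(x_i,x_N)-\int f(x,x_N)\mu(dx)\Big).$$
Exchangeability and Cauchy–Schwarz give
$$T_3''=\frac1{N-1}\int S\cdot\nabla_Nh\,d\mu^{\otimes N}\le\frac1{N-1}\Big(\frac DN\Big)^{1/2}\Big(\int h^{2-p}|S|^2d\mu^{\otimes N}\Big)^{1/2}.$$
We claim that the last integral is at most $CNI$.

Put $\bar a^2=\int|a|^2d\mu\le2I$, which we may assume positive, and $\Lambda=N\bar a^2+\sum_{i<N}|a(x_i)|^2$. The set $B=\{|a|>\sqrt N\bar a\}$ satisfies $\mu(B)\le1/N$ and $N\int_B|a|d\mu\le\sqrt N\bar a$. Let $n_B$ count the $i<N$ with $x_i\in B$. Define $S'$ like $S$, with $f1_{B^c}(x)$ in place of $f$. Applying Cauchy–Schwarz to the terms with $x_i\in B$ gives
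$$|S|\le CY\sqrt\Lambda,\qquad Y=1+\sqrt{n_B}+\frac{|S'|}{\sqrt N\bar a}.$$

By Rosenthal's inequality conditionally on $x_N$, all moments of $Y$ under $\mu^{\otimes N}$ are bounded. Deleting an index $i<N$ changes $Y$ by at most $C$ and makes it independent of $x_i$. Hence $\int Y^m\Lambda\,d\mu^{\otimes N}\le C_mN\bar a^2$ for every $m$. Also $\int h\Lambda\,d\mu^{\otimes N}\le2NI$. Young's inequality gives $h^{2-p}Y^2\le h+Y^{2/(p_*-1)}$, and the claim follows.

Thus $T_3''\le C\sqrt{DI}/N$. Collecting the terms, for large $N$,
$$\dot E\le-cE+C\omega E+C(1+D)/N^2.$$
Since $E(0)=0$ and both $\omega$ and $D$ have bounded integrals, $E\le C/N^2$. ∎

## 5. The Rényi bound on the torus

### 5.1 Regularization

Put $M=J-\beta I$, $q=3d$ and $q'=q/(q-1)$. Let
$$\mathcal E=\frac1{N-1}\sum_{i<j}g(x_i-x_j),$$
so that the drift is $b_i=M\nabla_i\mathcal E$. We write $|x|$ for the distance to $0$ on the torus.

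Standard heat kernel bounds give the following for $g_\eta=g*\gamma_\eta$, uniformly in $\eta\in[0,1]$:
$$\Delta g_\eta\le C,\qquad g_\eta\ge-C,\qquad|\nabla g_\eta|\le C|x|^{-s-1},\qquad|x||\nabla g_\eta|\le C(g_\eta+C).\tag{5.1}$$
The first bound uses $s\le d-2$. Also $|g_\eta|\le C|x|^{-s}$ if $s>0$, and $|g_\eta|\le C(1+|\log|x||)$ if $s=0$. In particular $\operatorname{div}K\ge-C$, and $|K|$ is dominated by a fixed function in $L^{q'}$.

The singular system has no collisions. Indeed $L\mathcal E=\Delta\mathcal E-\beta|\nabla\mathcal E|^2\le CN$, while $\mathcal E$ is bounded below and blows up at collisions. Hence the systems with potential $g_\eta$ converge pathwise to it as $\eta\to0$.

The mean-field solutions also converge, by Lemma 5.1 below, compactness, and uniqueness of smooth solutions. It thus suffices to prove $(\star)$ uniformly in $\eta>0$. In Sections 5 and 6 we write $g$ for $g_\eta$.

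The log-Sobolev inequality on a unit torus of any dimension implies, for $\rho\ge0$ with $\int\rho\le1$ and $X=\int\rho^q$,
$$\int|\nabla\rho^{q/2}|^2\ge\int\rho^q\log\frac{\rho^q}X\ge\frac{X\log X}{q-1}.\tag{5.2}$$
The second inequality is Jensen's inequality for $\log\rho^{1-q}$ under $\rho^q/X$.

The next lemma is essentially known [4].

**Lemma 5.1.** *We have $c\le\mu_t\le C$, and $\|\mu_t-1\|_{C^m}\le C_me^{-c_mt}$ for every $m$.*

*Proof.* Since $\operatorname{div}K\ge-C$,
$$\frac d{dt}\int\mu^q\le-\int|\nabla\mu^{q/2}|^2+C\int\mu^q.$$
By (5.2), $\|\mu_t\|_q$ is bounded. Hence $K*\mu$ is bounded and the flux $\mu K*\mu$ is bounded in $L^q$.

Duhamel's formula on time intervals of length at most one then bounds $\mu$ in $C^{1/2}$. As $K\in L^1$, the flux has the same Hölder regularity as $\mu$. Each further use of Duhamel's formula gains any fraction of a derivative, so all $C^m$ norms are bounded.

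Since $\hat g\ge0$, we have $\frac d{dt}\int\mu\log\mu\le-\int|\nabla\mu|^2/\mu$. So $\|\mu_t-1\|_1$ decays exponentially, and the $C^m$ norms follow by interpolation. The lower bound follows from this for large $t$, and from the minimum principle for bounded $t$. ∎

### 5.2 The modulated Gibbs measure

Following [3, 15], we use the unnormalized reference measure
$$Q_t=e^{-\beta U_{\mu_t}(g)}\mu_t^{\otimes N}.$$
For a vector field $v$, let $\psi_v(x,y)=\nabla g(x-y)\cdot(v(x)-v(y))$.

**Lemma 5.2.** *Let $\mu\le C$ be a probability density. Then $\int e^{-aU_\mu(g)}d\mu^{\otimes N}\le C_a$ for every $a\ge0$. Moreover, there is $c>0$ such that*
$$\int e^{-\beta U_\mu(g)+U_\mu(\psi_v)}d\mu^{\otimes N}\le C\qquad\text{whenever }\|\nabla v\|_\infty\le c.$$
*Both bounds also hold for $\eta=0$.*

*Proof.* Split $g=g^\sharp+g^\flat$, where $g^\sharp=\int_0^\delta\gamma_{\tau+\eta}\tau^{\alpha-1}d\tau\ge0$. Then $\|g^\sharp\|_2\le C\delta^{\alpha-d/4}$, which tends to zero with $\delta$ because $s<d/2$.

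The function $g^\flat$ is bounded, and its Fourier coefficients are nonnegative away from zero. So $\sum_{i,j}\widetilde{g^\flat}(x_i,x_j)\ge0$, which gives $U_\mu(g^\flat)\ge-C_\delta$. For small $\delta$, Lemma 3.1 applies to $ag^\sharp$ and proves the first bound.

For the second bound, apply Lemma 3.1 to $\beta g^\sharp-\psi_v$. If $\beta>0$, then (5.1) gives $|\psi_v|\le C\|\nabla v\|_\infty(g^\sharp+C_\delta)$. The hypotheses hold if we choose first $\delta$, then $c$, small. If $\beta=s=0$, then simply $|\psi_v|\le C\|\nabla v\|_\infty$. ∎

**Lemma 5.3.** *Let $w=g*\mu_t$, $\theta=\log\mu_t+\beta w$ and $v=M\nabla\theta$. Then $\partial_tQ=L^*Q-U_{\mu_t}(\psi_v)Q$.*

*Proof.* Write $Q=e^{-\beta\mathcal E}F$, where $\log F=\sum_i\theta(x_i)-\frac{\beta N}2\int w\,d\mu$. Since $J$ is antisymmetric,
$$L^*Q=e^{-\beta\mathcal E}\Big(\Delta F+\sum_i\nabla_i\mathcal E\cdot M\nabla_iF\Big).$$
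Hence
$$\frac{(L^*-\partial_t)Q}Q=\frac1{N-1}\sum_{i<j}\psi_v(x_i,x_j)-\sum_i\big(\partial_t\theta-\Delta\theta-|\nabla\theta|^2\big)(x_i)+\beta N\int w\,\partial_t\mu.$$
The mean-field equation gives
$$\partial_t\log\mu=\Delta\theta+|\nabla\theta|^2+v\cdot\nabla w,\qquad\beta\,\partial_t\mu=-\operatorname{div}(\mu v).$$
Consequently
$$\partial_t\theta-\Delta\theta-|\nabla\theta|^2=v\cdot\nabla w-g*\operatorname{div}(\mu v)=\int\psi_v(\cdot,y)\mu(dy),$$
and $\beta\int w\,\partial_t\mu=\int v\cdot\nabla w\,d\mu=\frac12\int\psi_v\,d\mu^{\otimes2}$. These are exactly the centring terms in $U_\mu(\psi_v)$. ∎

By Lemmas 5.1–5.3, Lemma 3.2 applies with $\omega=Ce^{-ct}$. It yields a bound in $L^{p_1}(Q_t)$ for some $p_1>1$. Hölder's inequality and the first part of Lemma 5.2 convert this into a bound relative to $\mu_t^{\otimes N}$, with any smaller exponent.

Thus for each $p_0\in(1,2]$ there is $p>1$ such that, for all bounded $\sigma\ge0$ and $t\ge r\ge0$,
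$$\Big\|\frac{e^{(t-r)L^*}\sigma}{\mu_t^{\otimes N}}\Big\|_{L^p(\mu_t^{\otimes N})}\le C\,\Big\|\frac\sigma{Q_r}\Big\|_{L^{p_0}(Q_r)}.\tag{5.3}$$

### 5.3 The initial layer

When $s>0$, we cannot take $\sigma=\mu_0^{\otimes N}$ in (5.3). Independent particles may start very close together, and the right side diverges as $\eta\to0$. We show that such pairs separate within time $1/N$.

From now on $N$ is large, and $\epsilon_N$ denotes any quantity bounded by $C\exp(-cN^c)$.

**Proposition 5.4.** *There is $p\in(1,2]$ such that, for every $t\ge0$, we can write $P_t=P_t^{\rm g}+P_t^{\rm b}$ with both parts nonnegative and symmetric, and*
$$\|P^{\rm g}_t/\mu_t^{\otimes N}\|_{L^p(\mu_t^{\otimes N})}\le C,\qquad\int P_t^{\rm b}\le\epsilon_N.$$

*Proof.* Let $m=\mu_0^{\otimes N}$. For $r\le1/N$, Lemma 5.1 shows that $\mu_r^{\otimes N}/m$ and $Q_r/Q_0$ lie between two positive constants.

**Step 1: an energy estimate.** Let $V\ge0$ be bounded. Solve $\partial_r\rho=L^*\rho-V\rho$ with $\rho_0=m$, and put $h=\rho/m$. By (5.1) and symmetrization,
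$$\frac{L^*m}m\le CN+\frac CN\sum_{i<j}|x_i-x_j|^{-s}.$$
If $s>0$, then $d\ge3$ and $|x|^{-s}\le\delta|x|^{-2}+C_\delta$. Hardy's inequality in $x_i$ therefore absorbs the sum into the gradient term of (3.1). In all cases,
$$\frac d{dr}\int h^2dm\le-\int\big(|\nabla h|^2+Vh^2\big)dm+CN\int h^2dm.\tag{5.4}$$
Taking $V=0$ proves the proposition for $t\le1/N$, with $P^{\rm b}=0$.

**Step 2: good configurations.** Put $r_*=N^{-0.9}$ if $d\ge3$, and $r_*=N^{-2}$ if $d=2$. Let $G_0$ be the set where all pair distances are at least $r_*$.

Partition $\mathbb T^d$ into cubes of side $\ell=1/\lceil N^{0.52}\rceil$. A *cell* is a product of $N$ cubes. Call a cell *crowded* if some cube occurs in it more than $N^{0.1}$ times. The crowded cells have total $m$-measure at most $\ell^{-d}(CN\ell^d)^{N^{0.1}}\le\epsilon_N$.

Let $W=g1_{|x|\ge r_*}$. Then $|W|\le CN^{0.9}$ and $\|W\|_2\le C$. By (U2),
$$m(|U_{\mu_0}(W)|>y)\le Ce^{-cy}\qquad\text{for }0\le y\le N^{0.1}.$$
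On $G_0$, the quantities $U_{\mu_0}(g)$ and $U_{\mu_0}(W)$ differ only in their centring terms. The difference is at most $CN\int_{|x|<r_*}|g|\le C$.

Let $B$ be the union of the crowded cells and $\{|U_{\mu_0}(W)|>N^{0.1}\}$, and let $G=G_0\setminus B$. Then, for small $a\ge0$,
$$m(B)\le\epsilon_N,\qquad\int_Ge^{aU_{\mu_0}(g)}dm\le C.\tag{5.5}$$

**Step 3: the system reaches $G\cup B$ quickly.** Take $V=\lambda1_{G\cup B}$ with $\lambda=\ell^{-2}\ge N^{1.04}$.

In an uncrowded cell, at most $CN^{1.1}$ pairs lie in equal or adjacent cubes. So the conditional $m$-probability of $G_0^c$ is at most $CN^{1.1}(r_*/\ell)^d\le\frac12$. By tensorization, $m$ conditioned on a cell has Poincaré constant at most $C\ell^2$. These two facts give, on each uncrowded cell,
$$\lambda\int h^2dm\le C\int\big(|\nabla h|^2+Vh^2\big)dm.$$
On crowded cells this is trivial, since $V=\lambda$ there. As $\lambda\gg N$, (5.4) yields $\|h_r\|_{L^2(m)}\le e^{-c\lambda r}$.

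**Step 4: restarting.** For $t\ge1/N$, Duhamel's formula gives
$$P_t=e^{(t-1/N)L^*}\rho_{1/N}+\lambda\int_0^{1/N}e^{(t-r)L^*}\big(1_B\rho_r+1_G\rho_r\big)dr.$$
Let $P_t^{\rm g}$ be the contribution of $1_G\rho_r$. The rest has mass at most $e^{-c\lambda/N}+Cm(B)^{1/2}\le\epsilon_N$.

For $p_0$ close to $1$, Hölder's inequality and (5.5) give
$$\|1_G\rho_r/Q_r\|_{L^{p_0}(Q_r)}^{p_0}\le C\int_Gh_r^{p_0}e^{(p_0-1)\beta U_{\mu_0}(g)}dm\le C\|h_r\|_{L^2(m)}^{p_0}.$$
Apply (5.3), and integrate in $r$ using $\int_0^\infty\lambda e^{-c\lambda r}dr\le C$. ∎

Let $\widehat P_t$ be $P^{\rm g}_t$ normalized to mass one. It satisfies the hypothesis of Theorem A, and $\|\widehat P_t-P_t\|_1\le\epsilon_N$.

## 6. Proof of Theorem C

To estimate the one-particle marginal we need pair correlations in $L^2$, whereas Theorem A controls them in entropy. We bridge the gap by showing that the pair density is bounded once a negligible mass is removed.

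### 6.1 A bounded pair density

We use an $L^q$ hierarchy in the spirit of [2], with a killing term that makes it work for all times. For a constant $R$ to be chosen, define
$$A_i=\frac1{N-1}\sum_{j\ne i}\big(|K(x_i-x_j)|\wedge R\big),\qquad A_*=1+\|K\|_1\sup_t\|\mu_t\|_\infty,$$
$$V=2q\sum_i(A_i-A_*)_+^2,\qquad\delta=\|(|K|-R)_+\|_{q'}.$$
The threshold $A_*$ does not depend on $R$, while $\delta\to0$ as $R\to\infty$, uniformly in $\eta$.

Hoeffding's inequality gives $\mu_r^{\otimes N}(A_i>A_*)\le e^{-2(N-1)/R^2}$. By Proposition 5.4, for fixed $R$ we therefore have $\int VP_r\le\epsilon_N$ for all $r$.

Fix $t>0$ and put $t_0=(t-N)_+$. On $[t_0,t]$, solve
$$\partial_r\rho=L^*\rho-V\rho,\qquad\rho(t_0)=P_{t_0}.$$
Then $0<\rho(r)\le P_r$. The time interval has length at most $N$, so $\|P_r-\rho(r)\|_1\le\epsilon_N$. In this section $\rho_k$ denotes the $k$-particle marginal of $\rho$. Put $t_1=0$ if $t\le N$, and $t_1=t-N/4$ otherwise.

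**Lemma 6.1.** *We have $\sup_r\int P_r^q\le e^{CN}$. If $R$ is a large enough constant, then $\rho_2\le C$ on $[t_1,t]$.*

*Proof.* **Step 1: the hierarchy.** The marginals satisfy
$$\partial_r\rho_k=\Delta\rho_k-\operatorname{div}(b^{(k)}\rho_k)-\operatorname{div}F-V_k\rho_k.\tag{6.1}$$
Here $b^{(k)}$ is the drift due to interactions among the first $k$ particles, so $\operatorname{div}b^{(k)}\ge-Ck$. The other terms are
$$F_i=\frac1{N-1}\sum_{j>k}\int K(x_i-x_j)\rho\,dx_{>k},\qquad V_k\rho_k=\int V\rho\,dx_{>k}.$$
With $W_k=(\int\rho_{k+1}^q\,dx_{k+1})^{1/q}$, we have
$$|F_i|\le A_*\rho_k+\int(A_i-A_*)_+\rho\,dx_{>k}+\delta W_k.$$
By Cauchy–Schwarz,
$$|F|^2\le3kA_*^2\rho_k^2+\frac3{2q}V_k\rho_k^2+3k\delta^2W_k^2.$$

Let $X_k=\int\rho_k^q$. Testing (6.1) with $q\rho_k^{q-1}$ gives
$$\dot X_k\le-\int|\nabla\rho_k^{q/2}|^2+CkX_k+\frac{q(q-1)}2\int\rho_k^{q-2}|F|^2-q\int V_k\rho_k^q.$$
The last term absorbs the $V_k$ part of $|F|^2$. By (5.2) and Hölder's inequality, $y_k=\log X_k$ satisfies
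$$\dot y_k\le-\frac{y_k}{q-1}+C_1k+C_1k\,\delta^2e^{2(y_{k+1}-y_k)/q}\,1_{k<N},\tag{6.2}$$
with $C_1$ independent of $R$.

For $k=N$ we have $F=0$, so the same inequality holds without killing. It gives $\log\int P_r^q\le C_2N$ for all $r$, which is the first assertion. We take $C_2\ge\log\int\mu_0^q$.

**Step 2: a barrier.** Fix $a>\max(C_2,2C_1(q-1))$. Then fix $R$ so large that $\delta^2e^{2a/q}\le1$. Define
$$z_k(r)=ak+C_2Ne^{-(r-t_0)/(q-1)}1_{t_0>0}.$$
At time $t_0$ we have $y_k<z_k$ for all $k$. When $t_0>0$, this uses $y_k\le y_N$, which follows from Jensen's inequality.

Suppose that $y_k=z_k$ for some $k$, and consider the first time this happens. Then $y_{k+1}-y_k\le a$ if $k<N$, so (6.2) gives
$$\dot y_k\le-\frac{z_k}{q-1}+2C_1k<\dot z_k.$$
This is impossible. Hence $\|\rho_2\|_q\le\|\rho_3\|_q\le C$ on $[(t_1-1)_+,t]$.

**Step 3: from $L^q$ to $L^\infty$.** For $k=2$ we now have $\|F\|_q\le C\|K\|_{q'}\|\rho_3\|_q\le C$. Let $T_\tau$ be the semigroup generated by $\Delta-\operatorname{div}(b^{(2)}\,\cdot)$ on $\mathbb T^{2d}$.

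Since $\operatorname{div}b^{(2)}\ge-C$, both $T_\tau$ and its adjoint are bounded on $L^1$ for $\tau\le1$. Both also obey the energy inequality $\frac d{d\tau}\|\varphi\|_2^2\le-2\|\nabla\varphi\|_2^2+C\|\varphi\|_2^2$. Nash's inequality, duality and interpolation then give
$$\|T_\tau\|_{\infty\to\infty}\le C,\qquad\|T_\tau\|_{q\to\infty}\le C\tau^{-d/q}=C\tau^{-1/3}\qquad(0<\tau\le1).$$

Apply Duhamel's formula to (6.1) on $[(r-1)_+,r]$ and discard the killing term. The initial term is bounded, by the second estimate if $r\ge1$ and by the first if $r<1$.

Split the forcing over the intervals $[r-2\tau,r-\tau]$ with $\tau=2^{-j}$, $j\ge1$. On such an interval, the solution $z$ with forcing $-\operatorname{div}F$ and zero initial value satisfies
$$\frac d{dr}\|z\|_q^2\le C\|z\|_q^2+C\|F\|_q^2.$$
So $\|z(r-\tau)\|_q\le C\tau^{1/2}$, and its contribution at time $r$ is at most $C\tau^{1/6}$ in $L^\infty$. These contributions are summable. ∎

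### 6.2 The one-particle marginal

**Lemma 6.2.** *We have $\|\rho_1(t)-\mu_t\|_2\le C/N$.*

*Proof.* We work on $[t_1,t]$ and put $u=\rho_1-\mu$. The quantity $\|\sqrt\sigma-\sqrt{\sigma'}\|_2^2$ is at most $\|\sigma-\sigma'\|_1$. For probability densities it is also at most $H(\sigma|\sigma')$. Theorem A for $\widehat P$ and the bound $H(\widehat P^1|\mu)\le C/N$ therefore give
$$\|\sqrt{\rho_2}-\sqrt{\rho_1\otimes\rho_1}\|_2\le C/N,\qquad\|\sqrt{\rho_1}-\sqrt\mu\|_2^2\le C/N.$$
All these densities are bounded, by Lemma 6.1. So $\chi=\rho_2-\rho_1\otimes\rho_1+u\otimes u$ satisfies $\|\chi\|_2\le C/N$.

By (6.1) with $k=1$,
$$\partial_ru=\Delta u-\operatorname{div}(uK*\mu+\mu K*u)+S,\qquad S=-\operatorname{div}\int K(\cdot-y)\chi(\cdot,y)\,dy-V_1\rho_1.$$
We have $\|V_1\rho_1\|_2^2\le CN\int V\rho\le\epsilon_N$. Since $\chi$ is symmetric and $K$ is odd, the other term of $S$, tested against $\varphi$, equals
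$$\frac12\iint\chi(x,y)\,K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big).$$
Now $\|\nabla\varphi(\cdot+\xi)-\nabla\varphi\|_2\le C|\xi|^{3/4}\|\varphi\|_{H^{7/4}}$. Also $\int|K(\xi)|^2|\xi|^{3/2}d\xi\le C$, because $2s+\frac12<d$. Cauchy–Schwarz gives
$$\|S\|_{H^{-7/4}}\le C/N.$$

Let $\Pi$ remove the spatial mean, and set
$$z(r)=\int u(r)\,dx+\int_{t_1}^re^{(r-r')\Delta}\,\Pi S(r')\,dr'.$$
The first term is $O(\epsilon_N)$. Since $\|e^{\tau\Delta}\Pi\|_{H^{-7/4}\to L^2}\le C\tau^{-7/8}e^{-\tau}$, we get $\|z\|_2\le C/N$.

The function $v=u-z$ has mean zero and solves $\partial_rv=\Delta v-\operatorname{div}(uK*\mu+\mu K*u)$. We have $\int\nabla v\cdot K*v\le0$, because $\beta\hat g\ge0$. By Lemma 5.1, $\|K*\mu\|_\infty+\|\mu-1\|_\infty\le Ce^{-cr}$. The energy estimate is therefore
$$\frac d{dr}\|v\|_2^2\le-\|\nabla v\|_2^2+Ce^{-cr}\|v\|_2^2+\frac C{N^2}.$$
Either $t_1=0$ and $v(t_1)=0$, or $t-t_1=N/4$ and $\|v(t_1)\|_2\le C$. In both cases the Poincaré and Grönwall inequalities give $\|v(t)\|_2\le C/N$. ∎

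### 6.3 Conclusion

The error $e=\widehat P^1_t-\rho_1(t)$ satisfies $\|e\|_1\le\epsilon_N$ and $\|e\|_p\le C$. By interpolation, $\|e\|_{p_2}\le\epsilon_N$ for a fixed $p_2\in(1,p)$. Since $\Phi(1+x)\le C\min(x^2,|x|^{p_2})$, Lemma 6.2 gives
$$H(\widehat P^1_t|\mu_t)\le C\|\rho_1(t)-\mu_t\|_2^2+C\|e\|_{p_2}^{p_2}\le C/N^2.$$
Theorem A now yields $H(\widehat P_t^k|\mu_t^{\otimes k})\le Ck^2/N^2$.

Write $P_t=(1-w)\widehat P_t+w\check P_t$, where $\check P_t$ is a probability measure and $w\le\epsilon_N$. If $w>0$, Lemmas 5.1 and 6.1 give
$$H(\check P_t|\mu_t^{\otimes N})\le\log\int\frac{\check P_t^{\,2}}{\mu_t^{\otimes N}}\le CN+2\log(1/w).$$
By convexity of entropy, $H(P^k_t|\mu_t^{\otimes k})\le Ck^2/N^2+\epsilon_N$. This proves $(\star)$ for large $N$. The finitely many remaining $N$ are covered by $\int P_t^q\le e^{CN}$, whose proof holds for every $N$. ∎

## 7. Proof of Proposition D

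Here $g$ is again the singular potential. The process is a non-explosive elliptic diffusion on the connected set of collision-free configurations. It has the invariant probability $\pi\propto e^{-\beta\mathcal E}$, so $P_t\to\pi$. Also $\mu_t\to1$, by the entropy inequality in the proof of Lemma 5.1. By lower semicontinuity, it suffices to bound $H(\pi^k|1)$ from below. Translation invariance gives $\pi^1=1$.

**Part 1.** Let $\varphi(x)=\sqrt2\cos(2\pi e_1\cdot x)$ and $Y=\sum_i\varphi(x_i)$. Let $\lambda_1>0$ be defined by $-\Delta\varphi=\lambda_1\varphi$. With $\psi=\psi_{\nabla\varphi}$,
$$\nabla Y\cdot\nabla\mathcal E=U_1(\psi)+\lambda_1\hat g(e_1)Y.$$
The identity $\int\operatorname{div}(Y\nabla Y\,e^{-\beta\mathcal E})=0$ therefore reads
$$N=(1+\beta\hat g(e_1))\,\mathbb E_\pi Y^2+\frac\beta{\lambda_1}\mathbb E_\pi[YU_1(\psi)].$$
Jensen's inequality gives $\int e^{-\beta\mathcal E}\ge1$, so Lemma 5.2 with $\mu=1$ gives $\mathbb E_\pi U_1(\psi)^2\le C$. Hence
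$$\frac{\mathbb E_\pi Y^2}N\to\frac1{1+\beta\hat g(e_1)}<1.$$
It follows that $\mathbb E_\pi[\varphi(X_1)\varphi(X_2)]\le-c/N$.

Let $F=-\frac1{k-1}\sum_{i<j\le k}\varphi(x_i)\varphi(x_j)$. Then $\mathbb E_\pi F\ge ck/N$. Under Lebesgue measure $F$ has mean zero, and $\int e^{c|F|}\le C$ by Lemma 3.1. So $\log\int e^{\theta F}\le C\theta^2$ for small $\theta$. The entropy inequality gives
$$H(\pi^k|1)\ge c\,\theta k/N-C\theta^2.$$
Take $\theta$ to be a small multiple of $k/N$.

**Part 2.** The interactions of particles $1$ and $2$ with the others contribute at least $-C$ to $\mathcal E$. All terms of $\mathcal E$ involving $x_1$ or $x_2$ have mean zero in $(x_1,x_2)$. Applying Jensen's inequality in these two variables to the normalizing constant, we get
$$\pi^2(x,y)\le C\exp\Big(-\frac{\beta g(x-y)}{N-1}\Big).$$
Thus $\pi^2\le\frac12$ on $\{|x-y|\le cN^{-1/s}\}$, and $H(\pi^2|1)=\int\Phi(\pi^2)\ge cN^{-d/s}$. ∎
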